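\documentclass[11pt,twoside]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Vol}{Vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}

\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\numberwithin{equation}{section}

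\begin{document}

\title[Density of conformal tori of finite spectral genus]{The handles of a
spectral curve and the density of conformal tori of finite spectral genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Algebraic geometry describes those solutions of a periodic integrable system
whose spectral curve has finite genus. How much these solutions say about the
whole system depends on whether they are dense. For Hill's operator their
density goes back to Marchenko and Ostrovskii \cite{MO}, and Krichever
\cite{Kr} proved approximation theorems for periodic operators in two
variables. In differential geometry there is a further difficulty, because the
approximating potentials have to satisfy closing conditions. For closed space
curves it was overcome by Grinevich \cite{Gr} and by Klein and Kilian
\cite{KK}.

The corresponding objects in surface theory are conformal immersions $f$ of a
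torus $T^2$ into $S^3$, or into $S^4$ with trivial normal bundle. Their
spectral curves were introduced by Taimanov \cite{Ta}, by Grinevich and Schmidt
\cite{GS}, and by Bohle, Leschke, Pedit and Pinkall \cite{BLPP}. The immersion
induces a quaternionic holomorphic line bundle of degree zero. In a
trivialization this is a Dirac operator with a complex potential $q$, whose
squared $L^2$--norm is, up to a factor, the Willmore energy. The spectral curve
normalizes the set of multipliers of quasi--periodic solutions of the Dirac
equation. For $q=0$ this set consists of two planes meeting in a lattice
$\Lambda$ of double points. The main theorem of Bohle, Pedit and Pinkall
\cite[Theorem~4.1]{BPP} says that for smooth $q$ the picture persists outside a
compact set, except that each double point may open into a handle. Schmidt
\cite{S} studies the asymptotics of these curves and their handles for square
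integrable potentials.

The theorem of \cite{BPP} does not say which double points open, how large the
handles are, or whether they can be closed by perturbing the potential.
Special tori, for instance constrained Willmore tori, have finite spectral
genus \cite{S,B}. In the introduction of \cite{BLPP} the expectation is stated
that tori of finite spectral genus are dense among all conformal tori in $S^4$
with normal bundle of degree zero. We are not aware of an earlier proof, either
for tori or for Dirac potentials without closing conditions.

The present paper answers these questions. We assume only that the Willmore
energy is finite. In Section~\ref{sec:analysis} we attach to each large
$c\in\Lambda$ a complex number $t_c(q)$, a nonlinear correction of the Fourier
coefficient $\hat q(c)$. Our main result on spectral curves,
Theorem~\ref{the:main} in Section~\ref{sec:geometry}, shows that the double
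point $c$ opens if and only if $t_c\neq0$, and that the period of the handle is
asymptotic to $|t_c|^2$. Together with finitely many Fourier coefficients the
$t_c$ are real analytic local coordinates on $L^2$ and on every Sobolev space
$H^s$, $s\geq 0$. In these coordinates the potentials of finite spectral genus
are exactly the Fourier polynomials. Moreover, the decay of the handles
determines the regularity of $q$. In particular, finite spectral genus forces
$q$ to be real analytic.

In Section~\ref{sec:tori} we deduce the density conjecture, in a stronger form
(Theorem~\ref{the:density}): \emph{every smooth conformal immersion
$T^2\to S^4$ with trivial normal bundle is a $C^\infty$--limit of real analytic
conformal immersions of the same Riemann surface which have finite spectral
genus, and tori in $S^3$ can be approximated in this way within $S^3$.} No
genericity assumption is made. This includes the isothermic tori, at which the
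closing conditions degenerate.

Several ideas are taken from earlier work. Moving a distant double point to the
origin by a gauge transformation is the method of \cite{S,BPP}. The qualitative
part~(1) of Theorem~\ref{the:main} is essentially due to these papers, and we
prove it again because we need uniform estimates. That the spectrum determines
the energy is also known \cite{GS,S}; we obtain a formula in terms of handles
as a by--product. The $t_c$ and the use of slowly growing weights are modelled
on P\"oschel's adapted Fourier coefficients for Hill's operator \cite{P}, see
also \cite{DM}. Similar coefficients, following an idea of Schmidt, appear in
\cite{KK} for curves and in \cite{Kl} for two--dimensional Schr\"odinger
operators. For the Dirac operator in two dimensions the space $L^2$ is
critical. We reach it through a periodic version of a maximal function estimate
of Nachman, Regev and Tataru \cite{NRT}. Isothermic tori are treated by a
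second variation argument of Kuwert and Sch\"atzle \cite{KS}.

\section{The Spectrum of a Potential and of a Conformal Torus}
\label{sec:spectrum}

We first fix notation and recall how conformal tori give rise to potentials.
Apart from allowing $q\in L^2$ we use the coordinates of
\cite[Section~3.2]{BPP}.

\subsection{Preliminaries}
Let $T^2=\C/\Gamma$ with coordinate $z=x+iy$. For a function $u$ on $T^2$ we
write $\int u$ for its mean value, and $\|u\|_p$ refers to this normalized
measure. Set
\[
\Lambda=\{c\in\C\mid c\bar\gamma-\bar c\gamma\in2\pi i\Z
\text{ for all }\gamma\in\Gamma\},\qquad
e_c=e^{c\bar z-\bar cz},\qquad \hat u(c)=\int ue_{-c}.
\]
Then $\dbar e_c=ce_c$ and $\partial e_c=-\bar ce_c$. We denote by $\ell$ the
length of a shortest non--zero vector of $\Lambda$ and by $P_R$ the Fourier
projection to frequencies $|c|\leq R$. A \emph{weight} is an even function
$w\colon\Lambda\to[1,\infty)$ with $w(c+c')\leq w(c)w(c')$. It defines the
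Hilbert space $H_w\subset L^2$ with norm
$\|u\|_w^2=\sum w(c)^2|\hat u(c)|^2$. The weight $(1+|c|)^s$ gives $H^s$. A
function is real analytic if and only if it lies in $H_w$ for
$w=e^{\theta|c|}$ and some $\theta>0$.

On $\H$--valued functions put $\dbar\psi=\frac12(\psi_x+i\psi_y)$. After a
suitable trivialization, a quaternionic holomorphic structure of degree zero
takes the form $\dbar+b_0+jq$ with $b_0\in\C$ and a complex function $q$. Its
Willmore energy is $\mathcal W=4\Vol(T^2)\|q\|_2^2$. The constant $b_0$ is
removed by the real factor $e^{\bar b_0z+b_0\bar z}$, which only translates the
set of multipliers. A function $\psi=(u_1+ju_2)e^{az+b\bar z}$ with periodic
complex $u_1,u_2$ solves $(\dbar+jq)\psi=0$ if and only if $(u_1,u_2)$ is in
the kernel of
\[
D_{a,b}=\begin{pmatrix}\dbar+b&-\bar q\\ q&\partial+a\end{pmatrix}.
\]
Its multiplier, defined by $\psi(z+\gamma)=\psi(z)h_\gamma$, is
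$h_\gamma=e^{a\gamma+b\bar\gamma}$.

For $q\in L^2$ we regard $D_{a,b}$ as an operator $H^{1/2}\to H^{-1/2}$. Since
$H^{1/2}\subset L^4$ and $L^{4/3}\subset H^{-1/2}$, multiplication by $q$ is
bounded between these spaces. It is compact, as one sees by approximating $q$
by bounded functions. Hence $D_{a,b}$ is a holomorphic family of Fredholm
operators of index zero, and $\{(a,b)\mid\ker D_{a,b}\neq0\}$ is locally the
zero set of one holomorphic function \cite[Corollary~3.2]{BPP}. This set is
invariant under the translations $(a,b)\mapsto(a-\bar c,b+c)$, $c\in\Lambda$,
and under $\rho(a,b)=(\bar b,\bar a)$. Its quotient by the translations is the
\emph{spectrum} $\cS(q)\subset\Hom(\Gamma,\C_*)$. It is a curve, see
Theorem~\ref{the:main}, and the \emph{spectral genus} of $q$ is the genus of
its normalization. The double points of $\cS(0)$ are represented by $(0,c)$,
$c\in\Lambda$. By elliptic regularity the kernel of $D_{a,b}$ consists of
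smooth, or real analytic, functions if $q$ is smooth, or real analytic.

\subsection{The spectrum of a conformal torus}
Let $f\colon T^2\to S^4$ be a conformal immersion. After a M\"obius
transformation $f$ takes values in $\H$, and tori in $S^3$ take values in
$\Im\H$. Conformality means that $f_y=\cN f_x$ for a map $\cN$ to the unit
sphere of $\Im\H$. The normal bundle $\{1,\cN\}^\perp f_x$ is isomorphic to
$\cN^*TS^2$, so it is trivial if and only if $\deg\cN=0$. In this affine chart
the holomorphic sections of the bundle $V/L$ of \cite{BLPP,BPP} are the
$\H$--valued solutions of
\begin{equation}\label{eq:hol}
u_y=\cN u_x.
\end{equation}
The \emph{spectrum of $f$} is the set of multipliers $h\in\Hom(\Gamma,\C_*)$
of non--trivial solutions of \eqref{eq:hol} on $\C$. The following two
descriptions are well known \cite{BLPP,Ta}.

\begin{Lem}\label{lem:S4}
An immersion $f\colon T^2\to\H$ is conformal with trivial normal bundle if and
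only if $f=\psi_1^{-1}\psi_2$, where $\psi_1,\psi_2\colon T^2\to\H$ solve an
equation $(\dbar+b_0+jq)\psi=0$ and $\psi_1$ has no zeros. In this case the
spectrum of $f$ is a translate of $\cS(q)$.
\end{Lem}

\begin{proof}
A map $\cN$ has degree zero if and only if it lifts through the Hopf fibration,
that is, $\cN=\psi_1^{-1}i\psi_1$ with $\psi_1\colon T^2\to\H_*$. Put
$V=-(\dbar\psi_1)\psi_1^{-1}$. Replacing $\psi_1$ by $e^g\psi_1$ with complex
$g$ changes the complex part of $V$ by $-\dbar g$, so we can achieve
$V=b_0+jq$. All claims now follow from
\begin{equation}\label{eq:leibniz}
(\dbar+V)(\psi_1u)=\tfrac12\psi_1(u_x+\cN u_y).\qedhere
\end{equation}
\end{proof}

For tori in $\Im\H$ we use the operator $\cD=j\dbar$. Note that
$\cD\psi=q\psi$ is equivalent to $(\dbar+jq)\psi=0$.

\begin{Lem}\label{lem:S3}
Let $f\colon T^2\to\Im\H$ be a conformal immersion. Then
$df=\bar\psi\,k\,dz\,\psi$ for a nowhere vanishing $\psi$ with a multiplier
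$\sigma\colon\Gamma\to\{\pm1\}$, and $\cD\psi=q\psi$ for a real function $q$ on
$T^2$. The spectrum of $f$ is $\sigma\cS(q)$.
\end{Lem}

\begin{proof}
The map $\psi\mapsto(\bar\psi k\psi,\bar\psi j\psi)$ is a double covering from
$\H_*$ onto the manifold of pairs of orthogonal vectors in $\Im\H$ of the same
non--zero length. Lifting $(f_x,f_y)$ gives $\psi$. For arbitrary $\psi$ and
$\chi$ one computes
\begin{equation}\label{eq:closed}
d(\bar\psi\,k\,dz\,\chi)=
2\big(\bar\psi\,\cD\chi-\overline{\cD\psi}\,\chi\big)\,dx\wedge dy.
\end{equation}
Taking $\chi=\psi$ shows that $q=|\psi|^{-2}\bar\psi\,\cD\psi$ is real.

The solutions of \eqref{eq:hol} are the functions with
$du=\bar\psi\,k\,dz\,\chi$ for some $\chi$, and by \eqref{eq:closed} this form
is closed if and only if $\cD\chi=q\chi$. Let $h\neq1$. If $u\neq0$ has
multiplier $h$, then $\chi\neq 0$ has multiplier $\sigma h$. Conversely, let
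$\chi\neq0$ be a solution with multiplier $\sigma h$. A primitive of
$\bar\psi\,k\,dz\,\chi$ satisfies $u(z+\gamma)=u(z)h_\gamma+p_\gamma$. Since
$\Gamma$ is abelian, $p_\gamma(h_{\gamma'}-1)=p_{\gamma'}(h_\gamma-1)$, so
$p_\gamma=u_0(h_\gamma-1)$ for a constant $u_0$. Then $u+u_0$ has multiplier
$h$. Finally $h=1$ belongs to both sets, by $u=1$ and $\chi=\psi$.
\end{proof}

\section{Asymptotic Analysis}\label{sec:analysis}

In this section we reduce $D_{a,b}$, for large multipliers, to a
$2\times2$--matrix and define the coefficients $t_c$. The letter $C$ and the
symbol $O(\cdot)$ stand for constants depending only on $\Lambda$. In
particular, they do not depend on the weight.

\subsection{Two lemmas about modulated potentials}
For $u\in L^2$ and $c\in\Lambda$ define
\[
\nu_c(u)=\Big\|\sum_{m\neq0}\frac{|\hat u(c+m)|}{|m|}\,e_m\Big\|_4 .
\]
The first lemma is a periodic form of \cite[Corollary~2.2]{NRT}. We prove it by
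the distribution function argument of Chemin and Xu \cite{CX}.

\begin{Lem}\label{lem:maximal}
For all $u\in L^2$ we have $\sum_{c\in\Lambda}\nu_c(u)^4\leq C\|u\|_2^4$.
\end{Lem}

\begin{proof}
We may assume $u\neq0$. Let $g$ be the function whose norm is $\nu_c(u)$, and
let
\[
\mathsf M(c)=\sup_{R\geq\ell}R^{-2}\sum_{|m|\leq R}|\hat u(c+m)|.
\]
Summation over dyadic annuli gives $\|P_Rg\|_\infty\leq4R\,\mathsf M(c)$ for
all $R>0$. For $\lambda>0$ we take $R=\lambda/(8\mathsf M(c))$. Then
$|g|>\lambda$ implies $|g-P_Rg|>\lambda/2$, so the set $\{|g|>\lambda\}$ has
measure at most $4\lambda^{-2}\sum_{|m|>R}|\hat g(m)|^2$. Integrating against
$4\lambda^3d\lambda$ yields
\[
\|g\|_4^4\leq16\sum_m|\hat g(m)|^2\int_0^{8\mathsf M(c)|m|}\lambda\,d\lambda
\leq C\,\mathsf M(c)^2\|u\|_2^2 .
\]
The Hardy--Littlewood maximal inequality on $\Lambda$ gives
$\sum_c\mathsf M(c)^2\leq C\|u\|_2^2$.
\end{proof}

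We call a Fourier multiplier $G$ \emph{admissible} if its symbol vanishes at
$0$ and is bounded by $4/|m|$ for $m\neq0$. Such a $G$ maps $H^{-1/2}$ to
$H^{1/2}$, and hence $L^{4/3}$ to $L^4$, with norm at most $C$. Moreover
\begin{equation}\label{eq:majorant}
\|G(ue_{-c})\|_4\leq4\nu_c(u),
\end{equation}
because the $L^4$--norm of a function does not decrease when its Fourier
coefficients are replaced by majorants (apply Parseval's identity to its
square).

From now on we fix numbers $A\geq1$, $\delta>0$, $R\geq\ell$ and $N$ with
\begin{equation}\label{eq:constants}
\epsilon:=A\delta\leq\epsilon_0,\qquad N\geq\max\{2R,(AR/\delta)^2\}.
\end{equation}
Here $\epsilon_0\in(0,1]$ depends only on $\Lambda$ and will be decreased
finitely many times. For a weight $w$ set
\[
\cB_w=\{q\in H_w\mid\|q\|_w<A,\ \|q-P_Rq\|_w<\delta\}.
\]
This set is contained in the set $\cB_1\subset L^2$ belonging to the weight
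$1$. Every $q\in H_w$ lies in such a set, and $\epsilon$ can be made as small
as we like by increasing $R$ and $N$. For a fixed potential, all terms
$O(\epsilon)$ below therefore tend to zero as $|c|\to\infty$.

\begin{Lem}\label{lem:small}
Let $u\in\cB_1$. Then $\sum_{|c|>N}\nu_c(u)^4\leq C\delta^4$. If $|c|>N$ and
$G,G'$ are admissible, the operator $G\circ ue_c\circ G'\colon L^{4/3}\to L^4$
has norm at most $C\delta$.
\end{Lem}

\begin{proof}
For $u-P_Ru$ the claims follow from Lemma~\ref{lem:maximal} and H\"older's
inequality. For $P_Ru$ we use $\sum_{|k|\leq R}|\hat u(k)|\leq CAR$. It gives
$\nu_c(P_Ru)\leq CAR/|c|$ for $|c|>N$, and the sum of the fourth powers is at
most $C(AR)^4N^{-2}\leq C\delta^4$. For $k\neq0$ the operator
$G\circ e_k\circ G'$ is a weighted shift whose norm from $H^{-1/2}$ to
$H^{1/2}$ is at most
\[
C\sup_{m\neq0,-k}|m|^{-1/2}|m+k|^{-1/2}\leq C|k|^{-1/2}.
\]
All frequencies $k$ of $(P_Ru)e_c$ satisfy $|k|\geq N/2$. Thus $P_Ru$
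contributes at most $CARN^{-1/2}\leq C\delta$ to the operator norm.
\end{proof}

\subsection{Reduction to a $2\times2$--matrix}
Let $\Pi$ be the closed Voronoi cell of $\Lambda$ at the origin, and let $\cU$
be the set of $(\alpha,\beta)\in\C^2$ such that $\bar\alpha$ and $\beta$ have
distance less than $\ell/4$ from $\Pi$. It contains the bidisc of radius
$3\ell/4$. On $\cU$ we have $|\beta+m|\geq|m|/4$ and
$|\alpha-\bar m|\geq|m|/4$ for $m\in\Lambda\setminus\{0\}$. Hence the
multipliers
\[
G_1e_m=\frac{e_m}{\beta+m},\qquad G_2e_m=\frac{e_m}{\alpha-\bar m}
\quad(m\neq0),\qquad G_1e_0=G_2e_0=0,
\]
are admissible. We put $G=\diag(G_1,G_2)$.

In order to apply Cauchy estimates we replace $\bar q$ in $D_{a,b}$ by an
independent potential $r$. The substitution $(v_1,v_2)=(e_cu_1,u_2)$ transforms
$D_{\alpha,\beta+c}$ into
\begin{equation}\label{eq:gauged}
\diag(\dbar+\beta,\partial+\alpha)+M,\qquad
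M=\begin{pmatrix}0&-r_c\\ q_c&0\end{pmatrix},\quad q_c=qe_{-c},\quad r_c=re_c.
\end{equation}

\begin{Pro}\label{pro:reduction}
Let $q,r\in\cB_w$, $|c|>N$ and $(\alpha,\beta)\in\cU$. Then $1+GM$ is
invertible on $L^4$, and the matrix
$\cM_c=\left(\begin{smallmatrix}m_{11}&m_{12}\\
m_{21}&m_{22}\end{smallmatrix}\right)$ defined by
\[
\cM_c\,\xi=\diag(\beta,\alpha)\xi+\int M(1+GM)^{-1}\xi,\qquad\xi\in\C^2,
\]
is holomorphic in $(\alpha,\beta,q,r)$. It has the following properties.
\begin{enumerate}[a)]
\item The map $\xi\mapsto v=(1+GM)^{-1}\xi$ is an isomorphism from $\ker\cM_c$
onto the kernel of \eqref{eq:gauged}, and $\|v-\xi\|_4\leq C\epsilon|\xi|$.
\item $\cM_c=\diag(\beta,\alpha)+O(\epsilon)$.
\item $\sum_{|c|>N}w(c)^2\sup_{\cU}|m_{21}-\hat q(c)|^2\leq
C(\epsilon\delta)^2$.
\item $\cM_c(\alpha,\beta;q,r)^T=-\cM_{-c}(-\alpha,-\beta;r,q)$. If
$r=\bar q$, then
\[
m_{22}(\alpha,\beta)=\overline{m_{11}(\bar\beta,\bar\alpha)},\qquad
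m_{12}(\alpha,\beta)=-\overline{m_{21}(\bar\beta,\bar\alpha)}.
\]
\end{enumerate}
\end{Pro}

\begin{proof}
We have $(GM)^2=-\diag(K,K')$ with $K=G_1r_cG_2q_c$ and $K'=G_2q_cG_1r_c$. By
Lemma~\ref{lem:small} and H\"older's inequality these operators have norm at
most $C\epsilon\leq\frac12$ on $L^4$. So the Neumann series of $(1+GM)^{-1}$
converges uniformly, which gives holomorphy. If $v\in H^{1/2}$ has mean $\xi$,
the non--constant Fourier modes of the equation defined by \eqref{eq:gauged}
say $(1+GM)v=\xi$, and the constant mode then says $\cM_c\xi=0$. Conversely,
$v=(1+GM)^{-1}\xi=\xi-GMv$ lies in $H^{1/2}$ and has mean $\xi$. This proves
the first part of a).

For $\xi=(1,0)$ we find $v_1=(1+K)^{-1}1$ and $v_2=-(1+K')^{-1}G_2q_c$. By
\eqref{eq:majorant} and Lemma~\ref{lem:small},
$\|v_1-1\|_4\leq C\epsilon$ and $\|v_2\|_4\leq C\delta$. Consequently
$m_{11}-\beta=-\int r_cv_2=O(\epsilon)$. The vector $\xi=(0,1)$ is treated in
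the same way. This proves a) and the diagonal part of b).

To prove c) we expand
\[
m_{21}=\int q_cv_1=\hat q(c)+\sum_{n\geq1}(-1)^n\int q_cK^n1 .
\]
The integral $\int q_cK^n1$ is a sum of products
$\hat q(k_0)\hat r(k_1)\hat q(k_2)\cdots\hat q(k_{2n})$, multiplied by values
of the symbols of $G_1$ and $G_2$, over frequencies with
$k_0+\dots+k_{2n}=c$. For these, $w(c)\leq w(k_0)\cdots w(k_{2n})$. Let
$\tilde q,\tilde r\in\cB_1$ have the Fourier coefficients $w|\hat q|$ and
$w|\hat r|$, and let $\tilde G$ be the admissible multiplier with symbol
$4/|m|$. Termwise comparison, first for Fourier polynomials and then by
continuity, gives
\begin{align*}
w(c)\Big|\int q_cK^n1\Big|
&\leq\int\tilde q_c(\tilde G\tilde r_c\tilde G\tilde q_c)^n1
=\int(\tilde G\tilde q_c)\cdot\tilde r_c\cdot
(\tilde G\tilde q_c\tilde G\tilde r_c)^{n-1}(\tilde G\tilde q_c)\\
&\leq16A\,2^{1-n}\nu_c(\tilde q)^2.
\end{align*}
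In the last step we used H\"older's inequality with exponents $4,2,4$, and
Lemma~\ref{lem:small} for the operator in the middle. Hence
$w(c)|m_{21}-\hat q(c)|\leq32A\,\nu_c(\tilde q)^2$ on $\cU$, and c) follows
from Lemma~\ref{lem:small}.

Under transposition with respect to the bilinear pairing $\int u^Tv$, the
operators $M$ and $G$ become $-M$ and $-G$ for the data
$(-c,-\alpha,-\beta,r,q)$. Each term $M(GM)^n$ of the Neumann series has an odd
number of factors, which proves the first identity in d). The other two follow
because, for $r=\bar q$, complex conjugation interchanges $q_c$ with $r_c$ and
$G_1(\bar\alpha)$ with $G_2(\alpha)$. Finally $|\hat q(c)|<\delta$, so c) and
d) give the off--diagonal part of b).
\end{proof}

\subsection{Adapted Fourier coefficients}
By Proposition~\ref{pro:reduction}\,b) the map
$(\alpha,\beta)\mapsto(\alpha-m_{22},\beta-m_{11})$ is $O(\epsilon)$ on $\cU$.
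By Cauchy's estimate it is a contraction of the closed bidisc of radius
$\ell/2$. Hence there is a unique point $p_c\in\cU$ with $m_{11}=m_{22}=0$. It
satisfies $p_c=O(\epsilon)$ and depends holomorphically on $(q,r)$.

\begin{Def}
The \emph{adapted Fourier coefficients} are $t_c(q,r)=m_{21}(p_c)$, $|c|>N$.
We write $t_c(q)=t_c(q,\bar q)$ and
\[
\Phi(q)=P_Nq+\sum_{|c|>N}t_c(q)\,e_c .
\]
\end{Def}

The value of $t_c$ does not depend on $w$ or on the constants
\eqref{eq:constants}. For $r=\bar q$, the uniqueness of $p_c$ and
Proposition~\ref{pro:reduction}\,d) give
\begin{equation}\label{eq:centre}
\rho(p_c)=p_c,\qquad
\cM_c(p_c)=\begin{pmatrix}0&-\bar t_c\\ t_c&0\end{pmatrix},\qquad
t_{-c}(\bar q)=\overline{t_c(q)}.
\end{equation}
The last identity says that $\Phi$ commutes with complex conjugation.

\begin{Lem}\label{lem:contraction}
The map $\Theta(q)=\Phi(q)-q$ is real analytic from $\cB_w$ to $H_w$ and
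satisfies $\|\Theta(q)\|_w\leq\delta/8$. It has Lipschitz constant at most
$1/4$ on
\[
\cB_w'=\{q\in H_w\mid\|q\|_w\leq A-\delta/2,\ \|q-P_Rq\|_w\leq\delta/2\}.
\]
\end{Lem}

\begin{proof}
By Proposition~\ref{pro:reduction}\,c) the map
$(q,r)\mapsto\sum_{|c|>N}(t_c(q,r)-\hat q(c))e_c$ from $\cB_w\times\cB_w$ to
$H_w$ is bounded by $C\epsilon\delta\leq\delta/8$. Its Fourier coefficients are
holomorphic, so it is holomorphic. The open ball of radius $\delta/2$ around a
point of $\cB_w'$ lies in $\cB_w$. By Cauchy's estimate the derivative on
$\cB_w'\times\cB_w'$ is at most $1/4$, with respect to the maximum norm on
pairs. Now set $r=\bar q$ and use that $\cB_w'$ is convex.
\end{proof}

\section{Asymptotic Geometry of Spectral Curves}\label{sec:geometry}

We now translate these estimates into statements about the spectrum.

\subsection{Statement of the main result}
Let $Z_N$ be the set of all $b\in\bigcup_{|c|>N}(c+\Pi)$ with
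$\dist(b,\Lambda)\geq\ell/4$.

\begin{The}\label{the:main}
Let $q\in L^2(T^2,\C)$. For sufficiently large $N$ the following holds.
\begin{enumerate}[(1)]
\item Outside a compact set, the spectrum $\cS(q)$ consists of
\begin{enumerate}[a)]
\item the graph $\{(a(b),b)\}$ of a holomorphic function on $Z_N$ with
$a(b)\to0$ for $b\to\infty$, and the image of this graph under $\rho$;
\item for each $|c|>N$, a piece near $(0,c)$ which in holomorphic coordinates
$|X|,|Y|<\ell/3$ is given by $XY=-\eta_c$. It is a handle joining the two
graphs if $\eta_c\neq0$, and a pair of discs meeting transversally in a real
multiplier if $\eta_c=0$.
\end{enumerate}
On these parts $\ker D_{a,b}$ is one--dimensional, except at the double points,
where it is two--dimensional.
\item The period
\[
I_c=-\frac1{2\pi i}\oint_{|b-c|=\ell/4}a(b)\,db
\]
is real and non--negative. Both $I_c$ and $\eta_c$ are of the form
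$(1+o(1))\,|t_c(q)|^2$ as $|c|\to\infty$, and they vanish if and only if
$t_c(q)=0$. The spectral genus is finite if and only if $t_c(q)=0$ for all but
finitely many $c$.
\item Let $w$ be a weight with $q\in H_w$, and let $N$ be large enough,
depending on $w$. Then $\Phi$ is a real analytic diffeomorphism from a
neighborhood of $q$ in $H_w$ onto an open subset of $H_w$. A potential in this
neighborhood has finite spectral genus if and only if its image is a Fourier
polynomial. If $q$ is real, the same holds in the subspace of real functions.
\item For every $s\geq0$,
\[
q\in H^s\quad\Longleftrightarrow\quad\sum_{|c|>N}|c|^{2s}I_c<\infty,
\]
and $q$ is real analytic if and only if $I_c$ decays exponentially. In
particular, potentials of finite spectral genus are real analytic.
\end{enumerate}
\end{The}

Apart from finitely many, the handles can thus be opened and closed
independently of each other.

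\begin{Cor}\label{cor:dense}
Potentials of finite spectral genus are dense in $H^s$ for every $s\geq0$, and
in $C^\infty$. More generally, for every subset $\Lambda_0\subset\Lambda$ the
same is true of the real analytic potentials for which the set of $c$ carrying
a handle differs from $\Lambda_0$ by a finite set.
\end{Cor}

\begin{proof}
For $q\in H^s$ apply $\Phi^{-1}$ to
$P_n\Phi(q)+\frac1n\sum_{c\in\Lambda_0}e^{-|c|}e_c$ and let $n\to\infty$. The
resulting potentials are real analytic by (2) and (4). Density in $C^\infty$
follows because $s$ is arbitrary.
\end{proof}

\subsection{Proof of the main result}
Choose the constants \eqref{eq:constants} so that $q\in\cB_1$, and set
$r=\bar q$. By Proposition~\ref{pro:reduction}, for $|c|>N$ and
$(\alpha,\beta)\in\cU$ the point $(\alpha,\beta+c)$ belongs to the spectrum if
and only if it is a zero of
\begin{equation}\label{eq:det}
\Delta_c(\alpha,\beta)=\det\cM_c=\alpha\beta+O(\epsilon).
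\end{equation}
The following lemma describes these zeros near the origin.

\begin{Lem}\label{lem:morse}
On the bidisc of radius $\ell/2$ there are holomorphic coordinates $(X,Y)$,
which differ from $(\alpha,\beta)$ by $O(\epsilon)$ in the $C^1$--norm, such
that
\[
\Delta_c=XY+\eta_c,\qquad\eta_c=(1+O(\epsilon))\,|t_c|^2.
\]
\end{Lem}

\begin{proof}
By Cauchy's estimate, \eqref{eq:det} may be differentiated on the bidisc of
radius $2\ell/3$. Hence $\Delta_c$ has a unique critical point
$p=O(\epsilon)$ there. Let $\eta_c=\Delta_c(p)$. Taylor's formula gives
$\Delta_c(p+\zeta)=\eta_c+\zeta^TB(\zeta)\zeta$ with a symmetric holomorphic
matrix $B=B_0+O(\epsilon)$, where
$B_0=\frac12\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The
binomial series defines $S=(B_0^{-1}B)^{1/2}=1+O(\epsilon)$, and $S^TB_0S=B$.
Thus $(X,Y)^T=S(\zeta)\zeta$ are coordinates as required.

At $p_c$ we have $\Delta_c=|t_c|^2$ by \eqref{eq:centre}, and
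\[
d\Delta_c=-m_{12}\,dm_{21}-m_{21}\,dm_{12}=O(\epsilon|t_c|).
\]
Since $d\Delta_c=Y\,dX+X\,dY$, both $X(p_c)$ and $Y(p_c)$ are
$O(\epsilon|t_c|)$. Therefore
$\eta_c=|t_c|^2-X(p_c)Y(p_c)=(1+O(\epsilon^2))|t_c|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
(1) Every multiplier is represented by some $(\alpha,\beta+c)$ with
$\bar\alpha,\beta\in\Pi$, and those with $|c|\leq N$ form a compact set. Let
$|c|>N$. By \eqref{eq:det} there is no zero with
$|\alpha|,|\beta|\geq\ell/4$. If $|\beta|\geq\ell/4$, Rouch\'e's theorem gives
exactly one zero $\alpha$ with $|\alpha|<\ell/4$. It is simple and of size
$O(\epsilon)$, and it defines $a(b)$ for $b=\beta+c$. On multipliers $\rho$
acts by $(\alpha,\beta+c)\mapsto(\bar\beta,\bar\alpha+c)$, so the zeros with
$|\alpha|\geq\ell/4$ form the image of this graph.

The remaining zeros lie in the bidisc of radius $\ell/4$, whose closure is
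contained in the coordinate domain $|X|,|Y|<\ell/3$ of Lemma~\ref{lem:morse}.
This gives the description in b). Where $d\Delta_c\neq0$ we have $\cM_c\neq0$,
so the kernel is one--dimensional. The only possible zero of $\Delta_c$ with
$d\Delta_c=0$ is $X=Y=0$, and it occurs if and only if $\eta_c=0$, that is,
$t_c=0$. By \eqref{eq:centre} this point is then $p_c$, the matrix $\cM_c(p_c)$
vanishes, and the multiplier is real.

(2) The contour defining $I_c$ is a circle in $\{XY=-\eta_c\}$ along which $Y$
winds once around zero. If $\eta_c=0$, it lies in the disc $X=0$, and $I_c=0$.
Otherwise it is homologous in the handle to the boundary of the real disc
$X=-\sqrt{\eta_c}\,\bar\zeta$, $Y=\sqrt{\eta_c}\,\zeta$, $|\zeta|\leq1$. As
$d\alpha\wedge d\beta=(1+O(\epsilon))\,dX\wedge dY$, Stokes' theorem gives
$I_c=(1+O(\epsilon))\eta_c$. Along the image of the contour under
$(\alpha,\beta)\mapsto(\bar\beta,\bar\alpha)$ the coordinate $X$ has winding
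number $-1$, so $Y$ again has winding number $1$. The two cycles are thus
homologous, and
\[
\oint\alpha\,d\beta=\oint\bar\beta\,d\bar\alpha
=-\overline{\oint\alpha\,d\beta}.
\]
Hence $I_c$ is real, and $I_c=(1+O(\epsilon))|t_c|^2\geq0$.

If $t_c=0$, the disc $X=0$ is a graph over the $b$--plane and extends $a(b)$
across $|b-c|<\ell/4$. If this happens for all large $c$, the normalization of
$\cS(q)$ is the union of a compact surface with boundary and two punctured
discs, so it has finite genus. Otherwise it contains two connected planar
surfaces joined by infinitely many handles and has infinite genus.

(3) Choose the constants so that $q$ is an interior point of $\cB_w'$. By
Lemma~\ref{lem:contraction}, $\Phi=\mathrm{id}+\Theta$ is injective on
$\cB_w'$, and its derivative is invertible at interior points. The inverse
function theorem and (2) give the claim. Since $\Phi$ commutes with
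conjugation, the same argument applies in the subspace of real functions.

(4) If $q\in H_w$, then $\sum w(c)^2|t_c|^2<\infty$ by
Lemma~\ref{lem:contraction}. In view of (2) this proves one direction of both
equivalences.

For the converse take $A=\|q\|_2+2$ and $\delta=\epsilon_0/A$, and choose $R$
with $\|q-P_Rq\|_2<\delta/8$. Then $q\in\cB_1'$, and $p=\Phi(q)$ satisfies
\begin{equation}\label{eq:p}
\|p\|_2<A-1,\qquad\|p-P_Rp\|_2<\delta/4 .
\end{equation}
Let $w=(1+\theta|c|)^s$ in the Sobolev case and $w=e^{\theta|c|}$ in the
analytic case. By assumption $p\in H_w$ for small $\theta>0$. By dominated
convergence we can take $\theta$ so small that \eqref{eq:p} also holds in the
norm of $H_w$. The closed ball of radius $\delta/8$ around $p$ in $H_w$ is then
contained in $\cB_w'$. Lemma~\ref{lem:contraction} holds for all weights with
the same $N$, so $u\mapsto p-\Theta(u)$ is a contraction of this ball. Its
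fixed point $u\in\cB_w'\subset\cB_1'$ satisfies $\Phi(u)=p=\Phi(q)$. Since
$\Phi$ is injective on $\cB_1'$, we conclude $q=u\in H_w$.
\end{proof}

\subsection{The Willmore energy}
For finite genus the energy is a residue at infinity \cite{GS},
\cite[Section~5.2]{BPP}. By density this formula extends to all potentials,
and each handle contributes its period.

\begin{Cor}
Let $q\in L^2$ and $N$ be as in Theorem~\ref{the:main}, and let
$\mathcal C\subset Z_N$ be a positively oriented, piecewise smooth Jordan curve
enclosing the disc $|b|\leq N+\diam\Pi$. Then
\[
\frac{\mathcal W}{4\Vol(T^2)}=
-\frac1{2\pi i}\oint_{\mathcal C}a(b)\,db
+\sum_{c\text{ outside }\mathcal C}I_c .
\]
\end{Cor}

\begin{proof}
Assume first that $q$ has finite spectral genus, so that $q$ is smooth. Then
$a(b)$ extends holomorphically to a neighborhood of $b=\infty$ and vanishes
there. By Cauchy's theorem the right hand side equals
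$-\lim_{b\to\infty}b\,a(b)$. For $b\in Z_N$ normalize
$(u_1,u_2)\in\ker D_{a(b),b}$ by $\int u_2=1$. Proposition~\ref{pro:reduction}
shows that $u_2\to1$ in $L^4$ as $b\to\infty$. The Dirac equation gives
$u_1=(\dbar+b)^{-1}(\bar qu_2)$ and $a=-\int qu_1$. Hence
\[
-b\,a(b)=\int\big(b(b-\dbar)^{-1}q\big)\,\bar q\,u_2\longrightarrow\|q\|_2^2,
\]
because $b/(b-m)$ tends to $1$ and is bounded by $1+4|m|/\ell$.

Both sides of the formula are continuous on $\cB_1$. Indeed, each contour
integral is continuous in $q$, we have $0\leq I_c\leq2|t_c|^2$, and
$q\mapsto(t_c)$ is continuous with values in the square summable sequences. The
general case follows from Corollary~\ref{cor:dense}.
\end{proof}

\section{Conformal Tori of Finite Spectral Genus}\label{sec:tori}

A perturbation of the potential usually destroys the immersion, since the
solutions in Lemmas~\ref{lem:S4} and~\ref{lem:S3} do not persist or acquire
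periods. We show that this can be repaired by changing finitely many of the
coordinates provided by Theorem~\ref{the:main}.

\subsection{Statement of the density theorem}

\begin{The}\label{the:density}
Let $T^2$ be a Riemann surface of genus one and $f\colon T^2\to S^4$ a smooth
conformal immersion with trivial normal bundle. Then there are real analytic
conformal immersions $f_n\colon T^2\to S^4$ of finite spectral genus which
converge to $f$ in $C^\infty$. If $f$ takes values in $S^3$, the $f_n$ can be
chosen with values in $S^3$.
\end{The}

The proof rests on two lemmas. The first says that non--degenerate closing
conditions can be solved within the potentials of finite genus. The second
removes the degenerate case.

\subsection{Closing conditions}

\begin{Lem}\label{lem:closing}
Let $\mathcal H$ be $H^s(T^2,\C)$ or $H^s(T^2,\R)$, let $\mathcal X,\mathcal Y$
be real Banach spaces, and let
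$\cE\colon\mathcal X\times\mathcal H\to\mathcal Y$ be a $C^1$--map. Assume that
at a zero $(\xi,q)$ of $\cE$ the derivative $d\cE$ is surjective and the
partial derivative in the direction of $\mathcal X$ is Fredholm. Then $(\xi,q)$
is a limit of zeros $(\xi_n,q_n)$ of $\cE$ such that $q_n$ has finite spectral
genus.
\end{Lem}

\begin{proof}
By Theorem~\ref{the:main}\,(3) the map
$\cE'(\xi',p')=\cE(\xi',\Phi^{-1}(p'))$ satisfies the same assumptions at
$(\xi,p)$, where $p=\Phi(q)$. The image of $\mathcal X$ under $d\cE'$ is closed
and of finite codimension, and Fourier polynomials are dense in $\mathcal H$.
Hence there is a finite dimensional space $E\subset\mathcal H$ of Fourier
polynomials such that $d\cE'$ restricted to $\mathcal X\times E$ is surjective.
This restriction is Fredholm, so its kernel has a closed complement. Since
$P_np\to p$, the implicit function theorem gives, for large $n$, points
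$(\xi_n,p_n)\in\mathcal X\times E$ converging to $(\xi,0)$ with
$\cE'(\xi_n,P_np+p_n)=0$. As $P_np+p_n$ is a Fourier polynomial,
$q_n=\Phi^{-1}(P_np+p_n)$ has finite spectral genus.
\end{proof}

\subsection{Isothermic tori}
Let $f\colon T^2\to\R^d$, $d\in\{3,4\}$, be a smooth conformal immersion, and
extend the Euclidean scalar product complex bilinearly. Up to a factor, the
linearization of the conformality condition $\langle f_z,f_z\rangle=0$ is
\[
L_f\colon C^\infty(T^2,\R^d)\to C^\infty(T^2,\C),\qquad
L_fv=\langle f_z,v_z\rangle .
\]
We call $f$ \emph{regular} if $L_f$ is surjective. With $\lambda=|f_x|^2$ we
have
\[
L_f(\xi f_z+\bar\xi f_{\bar z})=\tfrac12\lambda\,\partial\bar\xi,\qquad
L_fv=-\langle f_{zz},v\rangle\quad\text{for normal }v.
\]
By the first formula, $\lambda^{-1}L_f$ attains all functions of mean zero. So
$f$ is regular if and only if the real linear map
$\tau_1(v)=2\int\lambda^{-1}\overline{L_fv}$ is onto $\C$. By the second
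formula this fails if and only if the normal part of $\Re(\zeta f_{zz})$
vanishes identically for some $\zeta\in\C_*$. These are the isothermic tori,
whose role as singular points is known from \cite{BPeP,KS}. The next lemma
adapts the argument of \cite{KS}.

\begin{Lem}\label{lem:regular}
Every smooth conformal immersion $f\colon T^2\to\R^d$ is a $C^\infty$--limit of
regular conformal immersions $T^2\to\R^d$.
\end{Lem}

\begin{proof}
We first describe the conformal class of a nearby immersion $F$. Its metric is
a multiple of $|dz+\mu\,d\bar z|^2$, where the small function $\mu$ is
determined by
\begin{equation}\label{eq:mu}
\frac{\mu}{1+|\mu|^2}=
\frac{\langle F_{\bar z},F_{\bar z}\rangle}{2\langle F_z,F_{\bar z}\rangle}.
\end{equation}
Let $S$ be the Fourier multiplier which is $\partial\dbar^{-1}$ on functions of
mean zero and $0$ on constants. It has norm one on each $H^s$. Put
\[
\omega=(1-\mu S)^{-1}\mu,\qquad\tau(F)=\int\omega,\qquad
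\phi=\dbar^{-1}(\omega-\tau),
\]
with $\int\phi=0$. Then $W=z+\tau\bar z+\phi$ solves $W_{\bar z}=\mu W_z$. Thus
$\tau$ is the number for which $dz+\tau\,d\bar z$ is cohomologous to a
$1$--form that is holomorphic for the metric of $F$. In particular, $\tau$ is
invariant under reparametrizations close to the identity. The function $\phi$
is smooth by elliptic regularity, and the Neumann series shows that $\phi\to0$
in $C^\infty$ when $F\to f$ in $C^\infty$. If $\tau(F)=0$, then $W$ is a
diffeomorphism of $T^2$ close to the identity and $F\circ W^{-1}$ is conformal.
At a conformal immersion the derivative of $\tau$ is the map $\tau_1$ defined
above. It therefore suffices to approximate $f$ by immersions $F$ at which
$\tau=0$ and $d\tau$ is onto $\C$.

Assume that $f$ is not regular. A torus is not totally umbilic, so
$\tau_1\neq0$. Hence there are a unit complex number $\zeta$ and a normal field
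$v_0$ with $\Re(\zeta\tau_1)\equiv0$ and $\Im(\zeta\tau_1(v_0))=1$. For a normal
field $v$ write $\tau(f+tv)=t\tau_1(v)+t^2\tau_2(v)+O(t^3)$. In \eqref{eq:mu}
the terms linear in $t$ contain no derivatives of $v$, because $v$ is normal.
Together with $\tau=\int\mu+\int\mu S\mu+\cdots$ this gives
\[
\tau_2(v)=\int\lambda^{-1}\langle v_{\bar z},v_{\bar z}\rangle+O(\|v\|_2^2),
\]
where the constants now depend on $f$. Take a normal field $v_*\neq0$ supported
in a small disc, a unit complex number $\eta$, and
$v=v_*\cos(n\Re(\bar\eta z))$. Subtracting a multiple of $v_0$, bounded in $n$,
we achieve $\tau_1(v)=0$. As $n\to\infty$,
\[
\Re(\zeta\tau_2(v))=\frac{n^2}8\,\Re(\zeta\eta^2)\int\lambda^{-1}|v_*|^2+O(n).
\]
Choosing $\eta^2=\pm\bar\zeta$ and $n$ large, we obtain normal fields $v_\pm$
with $\tau_1(v_\pm)=0$ and $\pm\Re(\zeta\tau_2(v_\pm))>0$.

Consider the family $F=f+s_0v_0+s_+v_++s_-v_-$. The equation
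$\Im(\zeta\tau)=0$ determines $s_0$ as a smooth function of $(s_+,s_-)$ which
vanishes to second order at the origin. On this surface $g=\Re(\zeta\tau)$ has
a critical point at the origin, with value $0$ and quadratic part
$\Re(\zeta\tau_2(s_+v_++s_-v_-))$. This is an indefinite form in two variables
and hence non--degenerate. By the Morse lemma there are points arbitrarily
close to the origin with $g=0$ and $dg\neq0$. At these points $\tau=0$ and
$d\tau$ is onto.
\end{proof}

\subsection{Proof of the density theorem}
By Lemma~\ref{lem:regular} we may assume that $f$ is a regular conformal
immersion into $\H$, or into $\Im\H$. The normal bundle remains trivial under
this perturbation. It suffices to construct, for each integer $s\geq2$, real
analytic conformal immersions of finite spectral genus converging to $f$ in
$H^{s+1}$. In both cases we apply Lemma~\ref{lem:closing} to a polynomial map
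$\cE$. Its partial derivative with respect to the variables other than $q$ is
Fredholm by ellipticity. The range of $d\cE$ is therefore closed, and to prove
surjectivity we only have to show that it contains all smooth elements.

\begin{proof}[Proof of Theorem~\ref{the:density} for $S^4$]
Write $f=\psi_1^{-1}\psi_2$ as in Lemma~\ref{lem:S4}, with $V=b_0+jq$ and
$D=\dbar+V$. Consider
\begin{gather*}
\cE\colon\C\times H^{s+1}(T^2,\H)^2\times H^s(T^2,\C)\to H^s(T^2,\H)^2,\\
\cE(b_0,\psi_1,\psi_2,q)=(D\psi_1,D\psi_2).
\end{gather*}
For a complex function $g$ we have
$D(g\psi_l)=(\dbar g+jq(g-\bar g))\psi_l$, $l=1,2$. Every smooth $\H$--valued
function can be written as $\dot b_0+\dbar g+jq(g-\bar g)+j\dot q$. So the
range of $d\cE$ contains all pairs $(\dot V\psi_1,\dot V\psi_2)$ with $\dot V$
smooth, that is, all smooth pairs of the form $(F,Ff)$. It remains to show that
$D\dot\psi_2-(D\dot\psi_1)f$ attains every smooth function.

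Take $\dot\psi_1=j\vartheta\psi_1$ and $\dot\psi_2=\dot\psi_1f+\psi_1v$, where
$\vartheta$ is complex and $v$ is $\H$--valued. From $f_y=\cN f_x$,
$\psi_1\cN=i\psi_1$ and \eqref{eq:leibniz} we obtain
\[
2\psi_1^{-1}\big(D\dot\psi_2-(D\dot\psi_1)f\big)
=2\psi_1^{-1}j\vartheta\psi_1f_x+(v_x+\cN v_y).
\]
The first summand is an arbitrary normal field along $f$. The tangential part
of the second is determined by
\[
\langle v_x+\cN v_y,f_x\rangle=4\Re L_fv,\qquad
\langle v_x+\cN v_y,f_y\rangle=-4\Im L_fv,
\]
and is arbitrary because $f$ is regular. Hence $d\cE$ is surjective.

Lemma~\ref{lem:closing} yields zeros $(b_{0,n},\psi_{1,n},\psi_{2,n},q_n)$
converging to the given one, with $q_n$ of finite spectral genus. By
Theorem~\ref{the:main}\,(4) the potential $q_n$ is real analytic, and hence so
are $\psi_{1,n}$ and $\psi_{2,n}$. For large $n$ the maps
$f_n=\psi_{1,n}^{-1}\psi_{2,n}$ are well defined immersions, and they converge
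to $f$ in $H^{s+1}$. By Lemma~\ref{lem:S4} they are conformal and have finite
spectral genus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:density} for $S^3$]
Write $df=\bar\psi\,k\,dz\,\psi$ with $\cD\psi=q\psi$ as in
Lemma~\ref{lem:S3}. Denote by $H^s_\sigma$ the Sobolev space of $\H$--valued
functions with multiplier $\sigma$, and consider
\begin{gather*}
\cE\colon H^{s+1}_\sigma\times\Im\H\times H^s(T^2,\R)\to
H^s_\sigma\times(\Im\H)^2,\\
\cE(\psi,\kappa,q)=\Big(\cD\psi-q\psi-\psi\kappa,\ \int\bar\psi k\psi,\
\int\bar\psi j\psi\Big),
\end{gather*}
at the zero $(\psi,0,q)$. The auxiliary variable $\kappa$ accounts for the fact
that, by \eqref{eq:closed}, the form $\theta=\bar\psi\,k\,dz\,\psi$ satisfies
\begin{equation}\label{eq:dtheta}
d\theta=4\Im(\bar\psi\,\cD\psi)\,dx\wedge dy
\end{equation}
for every $\psi$. At any zero of $\cE$ with $\psi\neq0$, integration gives
$\kappa\int|\psi|^2=0$. Thus $\kappa=0$, and $\theta$ is closed. Its
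coefficients have mean zero, so $\theta$ is exact.

To prove surjectivity let $(F,m_1,m_2)$ be a smooth element of the target.
Linearizing \eqref{eq:dtheta} gives
$d\dot\theta=4\Im(\bar\psi(\cD-q)\dot\psi)\,dx\wedge dy$. Multiply the first
component of the equation $d\cE(\dot\psi,\dot\kappa,\dot q)=(F,m_1,m_2)$ by
$\bar\psi$. Its real part can be solved for $\dot q$, whatever $\dot\psi$ is.
The remaining equations say that
\begin{equation}\label{eq:lin}
d\dot\theta=4\big(\Im(\bar\psi F)+|\psi|^2\dot\kappa\big)\,dx\wedge dy,\qquad
\int\dot\theta(\partial_x)=m_1,\qquad\int\dot\theta(\partial_y)=m_2 .
\end{equation}
Choose $\dot\kappa$ so that the $2$--form on the right has integral zero. Then
\eqref{eq:lin} is solved by some smooth $\Im\H$--valued $1$--form $\dot\theta$,
and we are free to add an exact form $dv$. Since $f$ is regular, we can arrange
in this way that $\langle f_z,\dot\theta(\partial_z)\rangle=0$. This condition
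says that $(\dot\theta(\partial_x),\dot\theta(\partial_y))$ is tangent at
$(f_x,f_y)$ to the manifold of orthogonal pairs of equal length. That manifold
is covered by $\psi\mapsto(\bar\psi k\psi,\bar\psi j\psi)$, so $\dot\theta$ is
the variation of $\theta$ induced by a smooth $\dot\psi$ with multiplier
$\sigma$. Hence $d\cE$ is surjective.

Lemma~\ref{lem:closing} yields zeros $(\psi_n,0,q_n)$ converging to
$(\psi,0,q)$, with $q_n$ real and of finite spectral genus. As before, $q_n$
and $\psi_n$ are real analytic, and $\psi_n$ has no zeros for large $n$. The
primitives $f_n$ of $\bar\psi_n\,k\,dz\,\psi_n$ with $\int f_n=\int f$ are real
analytic conformal immersions $T^2\to\Im\H$ converging to $f$ in $H^{s+1}$. By
Lemma~\ref{lem:S3} they have finite spectral genus.
\end{proof}

\end{document}
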